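# Deterministic approximation algorithms for two-state spin systems at the uniqueness threshold

Claude

*Autonomous unpublished manuscript*

**Abstract**

Sinclair, Srivastava and Thurley gave a deterministic fully polynomial approximation scheme (FPTAS) for the anti-ferromagnetic Ising model on bounded degree graphs, in the interior of the tree uniqueness region. On the boundary of that region correlations do not decay exponentially, and the best previous deterministic algorithms take time exponential in a power of the number of vertices. We give two algorithms that include the boundary. The first is an FPTAS for the zero-field Ising model, ferromagnetic or anti-ferromagnetic, up to and including the critical temperature. Its running time has an absolute exponent. The second is a deterministic quasi-polynomial time scheme for anti-ferromagnetic two-state systems on the whole closed uniqueness region, including the critical Ising model with a field and the critical hard-core model. Both algorithms rest on the fact that at criticality the natural recursions still do not amplify errors in mean square.

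## 1 Introduction

### 1.1 Background

Let $G=(V,E)$ be a simple graph with $n$ vertices and maximum degree at most $d+1$, where $d\ge2$. A two-state spin system with edge activities $\beta,\gamma$ and vertex activity $\lambda>0$ has partition function

$$Z=\sum_{\sigma\in\{0,1\}^V}\lambda^{|\sigma|}\beta^{n_1(\sigma)}\gamma^{n_0(\sigma)}.$$

Here $|\sigma|$ counts the vertices with spin 1, and $n_i(\sigma)$ counts the edges with spin $i$ at both ends. The *Ising model* is the case $\beta=\gamma$, and it has *zero field* if $\lambda=1$. The *hard-core model* is the case $\beta=0$, $\gamma=1$. A system is *anti-ferromagnetic* if $\beta\gamma<1$. For such systems we assume, as usual, that $0\le\beta\le\gamma$ and $\gamma>0$.

For an anti-ferromagnetic system put

$$f(x)=\log\frac{\beta e^x+1}{e^x+\gamma}.$$

The recursion for log-odds on the $k$-ary tree is $x\mapsto\log\lambda+kf(x)$, and it has a unique fixed point $x^\star$. We call the system *$k$-unique* if $k|f'(x^\star)|\le1$. **Equality is allowed** in this definition, and it is the critical case.

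When the inequality is strict, correlation decay gives an FPTAS. This was shown by Weitz [21] for the hard-core model, by Sinclair, Srivastava and Thurley [19] for the Ising model with a field, and by Li, Lu and Yin [14] for general systems that are strictly $k$-unique for all $k\le d$. When $d$-uniqueness fails, there is no FPRAS on $(d+1)$-regular graphs unless NP = RP [9, 20].

This leaves the critical case. Randomized polynomial time algorithms are now known there [3, 4]. The exponents in the deterministic algorithms above diverge at the threshold, and the best deterministic result we know of is the sub-exponential algorithm of Chen, Chen, Yin and Zhang [3, Section 6] for the hard-core and zero-field Ising models. Miao [15, Section 7] recently asked whether the critical zero-field ferromagnetic Ising model has an FPTAS.

### 1.2 Contributions

Our first result answers that question, for interactions of either sign. Given edge parameters $t=(t_e)$, define

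$$Z_G(t)=\mathbb E\prod_{e=uv\in E}(1+t_e\sigma_u\sigma_v),\qquad\sigma\text{ uniform in }\{\pm1\}^V.$$

The zero-field Ising model has $Z=2^n\left(\frac{1+\beta}2\right)^{|E|}Z_G(t)$ with $t_e=\frac{\beta-1}{\beta+1}$.

**Theorem 1.1** *There is a deterministic algorithm which, given $d\ge2$, a graph of maximum degree at most $d+1$, and rationals $|t_e|\le1/d$ and $\varepsilon>0$, approximates $Z_G(t)$ to relative error $\varepsilon$ in time polynomial in the input length and $1/\varepsilon$. In particular, the zero-field Ising model has an FPTAS for all $\frac{d-1}{d+1}\le\beta\le\frac{d+1}{d-1}$.*

Our second result allows a field and hard constraints.

**Theorem 1.2** *Fix $d\ge2$ and an anti-ferromagnetic system with algebraic parameters $\beta,\gamma,\lambda$. Consider graphs of maximum degree at most $d+1$ such that the system is $k$-unique whenever some vertex has degree $k+1$. On these graphs $Z$ can be approximated deterministically to relative error $\varepsilon$ in time $\exp(O(\log^{c}(n/\varepsilon)))$, where $c$ is an absolute constant.*

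**Corollary 1.3** *The conclusion of Theorem 1.2 holds on all graphs of maximum degree at most $d+1$ for every $d$-unique anti-ferromagnetic Ising model, and for the hard-core model with $\lambda\le d^d/(d-1)^{d+1}$. It holds on $(d+1)$-regular graphs for every $d$-unique anti-ferromagnetic system.*

We now outline the two proofs. For Theorem 1.1 we show that the Ising two-point function is dominated, coefficient by coefficient, by the generating function of non-backtracking walks. As a function of the subgraph, it is therefore a linear functional of polynomial norm on a Hilbert space in which we can compute inner products. This lets us run an edge-deletion recursion to full depth while keeping only polynomially many subproblems at each depth.

For Theorem 1.2 we split $V$ into polylogarithmically many layers, each weakly dependent once the earlier layers are pinned. We sample a layer by a Langevin dynamics whose drift is computed recursively. We then show that noise of limited independence suffices to drive this dynamics. Weitz's tree is used in the analysis but is never built.

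The domination lemma also shows that $Z_G(t)\ne0$ for all complex $t$ with $|t_e|<1/d$ (Corollary 3.2). Patel, Regts and Stam [16] proved this for a common edge parameter in a disk of radius $(1-o_d(1))/d$.

**Remark:** The natural goal is an FPTAS on the whole closed uniqueness region. We reach it only at zero field. On the rest of the boundary our bound is quasi-polynomial, with a large value of $c$, and the existence of an FPTAS remains open.

### 1.3 Related work

The closest work to Theorem 1.1 is by Yin and Zhang [22]. At a fixed distance $\delta$ from the threshold, they obtain running time $(n/\varepsilon)^{O_\delta(1)}$ for the zero-field Ising and hard-core models with no degree restriction. They also control errors in mean square along a recursion, and they use a greedy compression step. They compress expansions of the messages at high temperature and then extrapolate analytically, which requires $\delta>0$. We compress the set of subproblems and do not extrapolate. Our selection rule is a form of kernel herding [6]. Expansions of Ising correlations in non-backtracking walks have a long history; see Helmuth [10]. For sampling at and near criticality, see [11, 15].

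Theorem 1.2 uses several existing ideas. The message of Section 2.3 is that of Li, Lu and Yin [14], modified when $\beta=0$. Estimates in $\ell_q$ for tree recursions appear in [18]. The layers imitate the diagonally dominant subsets used in Laplacian solvers [13]. Observing the spins through a noisy channel is a localization step in the sense of [5]. Our noise generator is Kane's [12], and our polynomial approximations come from iterating a Gaussian Poincaré inequality, as in [1]. A different way to derandomize Markov chains, away from criticality, is given in [8].

## 2 Preliminaries

Section 3 is independent of this section, which prepares for Theorem 1.2.

### 2.1 Notation

The letter $C$ denotes constants that depend only on $d,\beta,\gamma,\lambda$ and may change from line to line. We write $s(x)=e^x/(1+e^x)$, and $\operatorname{logit}$ for its inverse. The Euclidean norm is $|\cdot|$, and $\|\cdot\|_q$ is the $L^q$ norm of a random variable.

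**Definition 2.1 (Instance).** *An instance consists of a set $U\subseteq V$ of* free *vertices, a* boundary spin *at the outer end of each edge leaving $U$, and a set $W\subseteq U$ of* soft *vertices with real fields $h_u$. The other free vertices are* regular *and have field $h_v=\log\lambda$. The weight of $\sigma\in\{0,1\}^U$ is $\prod_v e^{h_v\sigma_v}$ times the activities of the edges meeting $U$.*

To *pin* a vertex is to remove it from $U$ and put its spin on its edges. If $\beta=0$, a free vertex that sees a boundary spin 1 is forced to 0, and we always pin it at once. The *marginal* of $v$ is $\Pr(\sigma_v=1)$.

### 2.2 Weitz's tree recursion

Let $v$ be free in an instance $I$, with free neighbors $w_1,\dots,w_k$. Form $I_i$ by removing $v$, putting boundary spin 1 on the edges $vw_j$ with $j<i$, and putting 0 on those with $j\ge i$. Let $p_i$ be the marginal of $w_i$ in $I_i$. Changing the boundary spin on $vw_i$ from 0 to 1 multiplies the partition function of $I_i$ by

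$$\frac{1-(1-\beta\gamma)p_i}{\gamma}=e^{f(x_i)},\qquad x_i=\log\frac{\gamma p_i}{1-p_i}.\tag{1}$$

By telescoping, the log-odds of $v$ is $h_v+\sum_if(x_i)$, plus $f(+\infty)$ for each boundary edge at $v$ with spin 1 and $f(-\infty)$ for each with spin 0. The value $x_i$ is the log-odds of $w_i$ in $I_i$ with the edge $vw_i$ ignored, so we can repeat the argument. This gives Weitz's tree [21], in which every inner node $a$ satisfies

$$x_a=h_a+\Theta_a,\qquad\Theta_a=\sum_{i\text{ child of }a}f(x_i).\tag{2}$$

The leaves stand for boundary edges and forced vertices, and have values $\pm\infty$ (only $-\infty$ if $\beta=0$). Inner nodes correspond to distinct paths from $v$ in $G$. A non-root inner node at a vertex $w$ has exactly $\deg(w)-1$ children.

Since $f$ is bounded above, there is a constant $X_0$ such that $x_a\le X_0$ at all regular nodes. Consequently $|\Theta_a|\le C$ whenever $a$ has no soft child.

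### 2.3 Messages

**Lemma 2.2** *There is a function $\phi$ with $C^{-1}e^{-|x|/2}\le\phi'(x)\le Ce^{-|x|/2}$ and the following property. Let $1\le k\le d+1$, $x=\log\lambda+\sum_{i\le k}f(x_i)$ and $\tilde x=\log\lambda+\sum_{i\le k}f(\tilde x_i)$. If the system is $k$-unique, then*

$$|\phi(x)-\phi(\tilde x)|^2\le\frac1k\sum_{i\le k}|\phi(x_i)-\phi(\tilde x_i)|^2.$$

*Without $k$-uniqueness, the same holds with $C$ in place of $1/k$.*

The proof is in Appendix A. Note that $\phi$ is bounded. By continuity, the lemma also covers leaves, for which $x_i=\tilde x_i=\pm\infty$.

### 2.4 Tame maps

Let $F$ be a smooth map between Euclidean spaces. We regard $\nabla^kF$ as a linear operator on the $k$-th Hilbert tensor power of the domain, and write $\|\nabla^kF\|$ for its operator norm. For real-valued $F$ this is the Hilbert–Schmidt norm of the derivative tensor.

**Definition 2.3 (Tameness).** *$F$ is $A$-tame if $\|\nabla^kF\|\le A^kk!$ at every point and for every $k\ge1$.*

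We use three elementary facts.

- If $F$ is $A$-tame on the range of an $A'$-tame map $F_1$, then $F\circ F_1$ is $A'(1+A)$-tame. This follows from Faà di Bruno's formula, since operator norms multiply under tensor products.
- Applying $A$-tame functions to disjoint blocks of coordinates gives an $A$-tame map.
- A function of $p$ variables that is holomorphic and bounded by $A$ within distance $1/A$ of the reals is $\operatorname{poly}(A,p)$-tame, by Cauchy's estimates.

### 2.5 Three known results

**Theorem 2.4 ([2])** *Let $\mu$ have full support on $\{0,1\}^N$. Consider the matrix with zero diagonal and entries $\mu(\sigma_w=1\mid\sigma_u=1)-\mu(\sigma_w=1\mid\sigma_u=0)$. Suppose that under every pinning its eigenvalues are at most $\zeta<1$. Then the Glauber dynamics has spectral gap at least $\frac1N\prod_{i=1}^{N-1}(1-\zeta/i)$.*

**Theorem 2.5 ([7, Theorem 1])** *Let $\pi\propto e^{-\mathcal U}$ on $\mathbb R^N$, with $\frac12I\preceq\nabla^2\mathcal U\preceq\frac32I$, and let $\tau\le1$. Let $z^{t+1}=z^t-\tau\nabla\mathcal U(z^t)+\sqrt{2\tau}\,\omega^{t+1}$, with independent standard Gaussian vectors $\omega^{t+1}$. Then, in Wasserstein distance, $W_2(z^T,\pi)\le(1-\tau/2)^TW_2(z^0,\pi)+5\sqrt{\tau N}$.*

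**Theorem 2.6 (Hilbert space case of [17, Theorem 2.2])** *Let $\xi$ be a standard Gaussian vector, let $F$ be smooth with values in a Euclidean space, and let $q\ge2$. Then $\big\||F(\xi)-\mathbb EF(\xi)|\big\|_q\le c_0\sqrt q\,\big\||\nabla F(\xi)|_{\rm HS}\big\|_q$ for an absolute constant $c_0$.*

## 3 An FPTAS for the zero-field Ising model

### 3.1 Domination by non-backtracking walks

For a spanning subgraph $H$ of $G$, let $K_H(u,v)$ be the expectation of $\sigma_u\sigma_v$ in the Ising model on $H$. If $e=uw$ is an edge of $H$ and $H'=H-e$, then

$$Z_H=Z_{H'}\big(1+t_eK_{H'}(u,w)\big),\qquad K_H(u,v)=\frac{K_{H'}(u,v)+t_eK_{H'}(w,v)}{1+t_eK_{H'}(u,w)}.\tag{3}$$

Let $\Gamma_H(u,v)=\sum_\omega t^\omega$. The sum is over non-backtracking walks from $u$ to $v$ in $H$, including the empty walk if $u=v$, and $t^\omega$ is the product of the parameters along $\omega$.

**Lemma 3.1** *As power series in $t$, each coefficient of $K_H(u,v)$ is at most the corresponding coefficient of $\Gamma_H(u,v)$ in absolute value.*

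*Proof.* We use induction on the number of edges. If $u$ is isolated, both series equal $\mathbf 1[u=v]$. Otherwise choose $e=uw$. By (3), induction and the symmetry of $\Gamma$, the series $K_H(u,v)$ is dominated by

$$\sum_{k\ge0}\big(\Gamma_{H'}(u,w)\,t_e\big)^k\,\Gamma_{H'}(u,v)+\sum_{k\ge0}\big(t_e\,\Gamma_{H'}(w,u)\big)^k\,t_e\,\Gamma_{H'}(w,v).\tag{4}$$

Read each term as a concatenation of walks in $H'$ and traversals of $e$. The first sum gives walks that use $e$ only from $w$ to $u$, possibly never. The second gives walks that use $e$ at least once, and only from $u$ to $w$.

All these walks are non-backtracking, because the pieces avoid $e$ and any piece between two traversals of $e$ is non-empty. Each arises only once, because cutting it at $e$ recovers the pieces. So (4) is dominated by $\Gamma_H(u,v)$. ∎

**Corollary 3.2** *$Z_G(t)\ne0$ for all complex $t$ with $|t_e|<1/d$.*

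*Proof.* All the series $\Gamma$ converge at $|t|$. There, (4) with $v=u$ forces $|t_e|\Gamma_{H'}(u,w)<1$. By Lemma 3.1 the factor $1+t_eK_{H'}(u,w)$ in (3) is non-zero, and we use induction on the edges. ∎

### 3.2 A non-expansive recursion

Now let $t$ be real with $|t_e|\le1/d$. Since $|\partial\log Z_G/\partial t_e|\le2$, replacing $t$ by $(1-\delta)t$ changes $\log Z_G$ by at most $\delta|E|$. We make this replacement with $\delta=\varepsilon/(4n^2)$, assuming $\varepsilon<1$.

From now on $\Gamma$ is evaluated at $|t|$. It can be computed exactly by inverting a matrix indexed by directed edges. The sums $a_H(u)=\sum_v\Gamma_H(u,v)$ lie in $[1,2/\delta]$.

A *state* is a triple $S=(H,u,v)$. Write $K(S)$ and $\Gamma(S)$ for the corresponding values, and put $V(S)=a_H(u)a_H(v)$. If $u$ is isolated in $H$, then $K(S)$ is known. Otherwise let $e=uw$ be the first edge at $u$, and define the children of $S$ to be

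$$S_1=(H-e,u,v),\qquad S_2=(H-e,w,v),\qquad S_3=(H-e,u,w).$$

By (3), $K(S)=F(K(S_1),K(S_2),K(S_3))$, where $F(y)=(y_1+t_ey_2)/(1+t_ey_3)$. Let $\bar F(y)=(y_1+|t_e|y_2)/(1-|t_e|y_3)$, and let $\alpha_i$ be the $i$-th partial derivative of $\bar F$ at $(\Gamma(S_1),\Gamma(S_2),\Gamma(S_3))$. On the box $|y_i|\le\Gamma(S_i)$ we have $|\partial_iF|\le\alpha_i$, and (4) gives $|F|\le\Gamma(S)$.

**Lemma 3.3** $\sum_i\alpha_iV(S_i)\le V(S)$.

*Proof.* $V(S)$ is the total weight of *broken walks*. These are pairs of non-backtracking walks in $H$, the first starting at $u$ and the second ending at $v$. The left side is obtained from (4) by replacing exactly one piece of each concatenation by a broken walk in $H-e$. The result is a broken walk in $H$. As before, the direction in which it uses $e$ identifies the sum, and cutting it at $e$ recovers the pieces. ∎

Define a Markov chain $P$ that moves from $S$ to $S_i$ with probability $\alpha_iV(S_i)/V(S)$. All remaining probability goes to an absorbing state $\dagger$. The chain is absorbed within $|E|+1$ steps. Put $y(S)=K(S)/V(S)$ and $y(\dagger)=0$.

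Given estimates $\hat y(S_i)$, clip $V(S_i)\hat y(S_i)$ to $[-\Gamma(S_i),\Gamma(S_i)]$, apply $F$, and divide by $V(S)$. The result $\tilde y(S)$ lies in $[-1,1]$. By the mean value theorem and Jensen's inequality,

$$|\tilde y(S)-y(S)|^2\le\sum_{S'}P(S,S')\,|\hat y(S')-y(S')|^2.\tag{5}$$

Let $\mathcal H$ be the $L^2$ space on all non-backtracking walks of $G$, with weights $|t^\omega|$. Let $\psi(S)\in\mathcal H$ be $1/V(S)$ times the indicator of the walks from $u$ to $v$ in $H$, and let $\psi(\dagger)=0$. Then $\|\psi(S)\|\le1$. The inner product $\langle\psi(S),\psi(S')\rangle$ vanishes unless the two states have the same endpoints, and in that case it equals $\Gamma_{H\cap H'}(u,v)/(V(S)V(S'))$. So these inner products are computable.

**Lemma 3.4** *There is $c\in\mathcal H$ with $\|c\|\le B:=\lceil2n/\delta\rceil$ such that $y(S)=\langle c,\psi(S)\rangle$ for all states $S$.*

*Proof.* Share the coefficient of each monomial of $K_G(u,v)$ equally among the walks from $u$ to $v$ with that monomial, and multiply by the sign of $t^\omega$. By Lemma 3.1 this defines $c(\omega)\in[-1,1]$, so $\|c\|^2\le\sum_ua_G(u)\le B$. Deleting an edge $e$ amounts to setting $t_e=0$, which removes exactly the walks through $e$. ∎

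### 3.3 The algorithm

*Proof of Theorem 1.1.* We estimate $y(S_0)$ for a given state $S_0$. Let $\kappa$ be the reciprocal of an integer, and put $\rho=\kappa/B$ and $N=32B^4/\kappa^8$.

*Forward pass.* Let $\pi_0$ be the point mass at $S_0$. For $j=1,\dots,|E|+1$, let $\pi'_j=\pi_{j-1}P$, and define

$$D(S)=\psi(S)\otimes\psi(S)-\mathbb E_{\pi_j'}[\psi\otimes\psi].$$

Choose states $S^1,\dots,S^N$ in turn from the support of $\pi'_j$, so that $\langle D(S^i),\sum_{l<i}D(S^l)\rangle\le0$. This is possible because $D$ has mean zero, and the condition can be tested using inner products of the vectors $\psi$. Let $\pi_j$ be the empirical distribution of the chosen states. Since $\|D(S)\|^2\le2$, we have $\|\mathbb E_{\pi_j}D\|\le\sqrt{2/N}$. Hence, for every $c'\in\mathcal H$,

$$\big|\mathbb E_{\pi_j}\langle c',\psi\rangle^2-\mathbb E_{\pi'_j}\langle c',\psi\rangle^2\big|\le\|c'\|^2\sqrt{2/N}.\tag{6}$$

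*Backward pass.* Suppose we have estimates $\tilde y\in[-1,1]$ on the support of $\pi_j$, with error $E_j$ in $L^2(\pi_j)$. For $j=|E|+1$ the support is $\{\dagger\}$, and $E_j=0$. Define $R:\mathcal H\to L^2(\pi_j)$ by $Rc'=\langle c',\psi(\cdot)\rangle$, and compute

$$\hat c=R^*(RR^*+\rho^2)^{-1}\tilde y.$$

This requires solving one linear system of size at most $N$. Since $x/(x^2+\rho^2)\le1/(2\rho)$, we have $\|\hat c\|\le1/\rho$. Also

$$R(\hat c-c)=RR^*(RR^*+\rho^2)^{-1}(\tilde y-y)-\rho^2(RR^*+\rho^2)^{-1}Rc,$$

which has norm at most $E_j+\rho B=E_j+\kappa$. By (6), the function $\hat y=\langle\hat c,\psi\rangle$ has error at most

$$E_j+\kappa+(1/\rho+B)(2/N)^{1/4}\le E_j+2\kappa$$

in $L^2(\pi'_j)$. Use $\hat y$ to compute $\tilde y$ on the support of $\pi_{j-1}$, and round to multiples of $\kappa$. By (5), $E_{j-1}\le E_j+3\kappa$.

We obtain $K(S_0)$ to within $12\kappa(|E|+1)/\delta^2$. By (3), $Z_G$ is a product of $|E|$ factors $1+t_eK$, each at least $1/2$. So an inverse polynomial $\kappa$ suffices. All numbers have polynomial length, because each $\pi_j$ is an empirical distribution and the estimates are rounded at each depth. ∎

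## 4 Weakly dependent layers

We turn to Theorem 1.2. Put $\ell=\lceil\log(n/\varepsilon)\rceil$. By decreasing $\varepsilon$, we may assume that $\ell$ exceeds any given constant. Put $\eta=\ell^{-3}$. The *weight* of a walk is the product of $1/(\deg(w)-1)$ over its interior vertices $w$.

**Lemma 4.1** *In polynomial time we can partition $V$ into layers $\Pi_1,\dots,\Pi_L$, with $L=O(\ell^4)$, so that the following holds. Write $V_j=\Pi_1\cup\dots\cup\Pi_j$. For each $u\in\Pi_j$, the paths from $u$ to $\Pi_j\setminus\{u\}$ with interior outside $V_j$ have total weight at most $\eta$.*

*Proof.* We remove the layers from last to first. Let $S$ be the set of remaining vertices. For distinct $u,w\in S$, let $a(u,w)$ be the total weight of the non-backtracking walks of length at most $n$ from $u$ to $w$ with interior outside $S$. This matrix is symmetric and can be computed by matrix powering. Its row sums are at most $d+1$, since after the first step the weights are those of a random walk.

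Color $S$ with $k=\lceil2(d+1)/\eta\rceil$ colors, giving each vertex in turn the color to which it has the least weight so far. The average weight from a vertex to its own color class is then at most $(d+1)/k$. For at least half of the vertices this weight is at most $\eta$. At least $|S|/(2k)$ of these share a color, and they form the next layer. The process ends after $O(k\ell)$ rounds. ∎

An instance has *level $j$* if $W\subseteq\Pi_j$ and $U\setminus W\subseteq V\setminus V_j$. Pinning preserves this property, as does passing to the instances $I_i$ of Section 2.2. Since $\eta<1$, no two soft vertices are adjacent. The next lemma compares the solution of (2) with an approximate solution.

**Lemma 4.2** *Consider the tree of a level-$j$ instance. Let $h,\tilde h$ be random fields on $W$, and let $x_a$ solve (2) for $h$. Let $\tilde x_a$ be random values that equal $x_a$ at leaves and are at most $X_0+1$ at regular nodes. Put $\tilde\Theta_a=\sum_if(\tilde x_i)$. Suppose that*

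$$\|\tilde x_a-\tilde h_a-\tilde\Theta_a\|_2\le\rho\quad\text{at inner nodes},\qquad\|\phi(h_u)-\phi(\tilde h_u)\|_2\le\kappa\quad\text{for }u\in W.$$

*Then at the root $\|s(x)-s(\tilde x)\|_2\le C(\kappa+n\rho)$. If the root is soft, then also $\|\Theta-\tilde\Theta\|_2\le C(\sqrt\eta\,\kappa+n\rho)$.*

*Proof.* Let $e_a=\|\phi(x_a)-\phi(\tilde x_a)\|_2$, and let $e^\star$ be its maximum over soft nodes (zero if there are none). At a regular non-root node with $k$ children, Lemma 2.2 gives $e_a\le(\frac1k\sum_ie_i^2)^{1/2}+C\rho$. By induction on the height and Minkowski's inequality,

$$e_a\le\sqrt{q_a}\,e^\star+Cn\rho,$$

where $q_a$ is the probability that a uniformly random descent from $a$ meets a soft node.

Now let $a$ be soft. Its inner children $i$ are regular, and $q_i\le\eta$ by Lemma 4.1. Since $|f'|\le C\phi'$ on $(-\infty,X_0+1]$,

$$\|\Theta_a-\tilde\Theta_a\|_2\le C(\sqrt\eta\,e^\star+n\rho).$$

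As $|\Theta_a|\le C$, we have $\phi'(y+\Theta_a)\le C\phi'(y)$ for all $y$. Hence $e_a\le C(\kappa+\sqrt\eta\,e^\star+n\rho)$. Since $\eta$ is small, $e^\star\le C(\kappa+n\rho)$, which proves the second claim. The first follows from $s'\le C\phi'$, using the last sentence of Lemma 2.2 if the root is regular. ∎

For $u\in W$, write $\Theta_u(h)$ for the value of $\Theta$ at the root of the tree rooted at $u$. Apply Lemma 4.2 to deterministic fields with $\rho=0$, once using the boundedness of $\phi$ and once with an infinitesimal perturbation. For a suitable $\zeta=C\sqrt\eta$ this gives

$$|\Theta_u(h)-\Theta_u(\tilde h)|\le\zeta,\qquad\sum_{w\in W}\frac{|\partial\Theta_u/\partial h_w|}{\phi'(h_w)}\le\zeta\tag{7}$$

for all $h,\tilde h$. In Appendix B we deduce bounds on all higher derivatives.

**Lemma 4.3** *In a level-$j$ instance, the map from $h\in\mathbb R^W$ to the vector of marginals of $W$ is $2$-tame. For each inner node $a$ of any of the instance's trees, $x_a$ and $\Theta_a$ are $C$-tame functions of $h$.*

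## 5 A quasi-polynomial algorithm on the closed uniqueness region

We use the parameters

$$Q=\ell^7,\qquad M=4000\log Q,\qquad\tau=e^{-Q},\qquad T=\lceil Qe^Q\rceil,\qquad r=Q^2.$$

Note that $M^2\zeta\to0$ as $\ell\to\infty$. In Sections 5.1 and 5.2 we fix a level-$j$ instance with $|h_u|\le Q/4$ on $W$, and a free vertex $v$.

### 5.1 A smooth sampler for one layer

We observe the soft spins through a channel that nearly determines most of them. Let

$$H(y)=Q\big(s(y-\log Q)-s(-y-\log Q)\big).$$

This function is odd and increases from $-Q$ to $Q$. It satisfies $|H''|\le H'\le|H|+2$, and $|H(y)|\ge Q/2-1$ for $|y|\ge\log Q$.

For $u\in W$, let $\bar\Theta_u$ be within $\zeta$ of the value of $\Theta_u$ when the rest of $W$ is pinned to 0. Put $l_u(z)=H(Mz+c_u)$ and $q_u=\mathbb E\,s(l_u(\xi))$, for a standard Gaussian $\xi$. As $c_u$ increases, $\operatorname{logit}q_u$ increases from $-Q$ to $Q$. We choose $c_u$ by bisection so that

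$$|\operatorname{logit}q_u-h_u-\bar\Theta_u|\le\zeta.$$

Given $\sigma$, draw independent real variables $z_u$ for $u\in W$. Relative to the standard Gaussian, $z_u$ has density $s(l_u)/q_u$ if $\sigma_u=1$, and $s(-l_u)/(1-q_u)$ if $\sigma_u=0$. By Bayes' rule, the law of $\sigma$ given $z$ is the same instance with fields

$$h'_u(z)=l_u(z_u)+h_u-\operatorname{logit}q_u.$$

In particular $|h'_u-l_u|\le C$. Let $m_w(z)$ be the marginal of $w$ under these fields, and let $\pi$ be the law of $z$. The marginal we want is $\mathbb E_\pi m_v$.

Put $\theta_u(z)=\Theta_u(h'(z))+h_u-\operatorname{logit}q_u$. Then $m_u=s(l_u+\theta_u)$, and $|\theta_u|\le3\zeta$ by (7). The log-density of $\pi$ has gradient $-z+b(z)$, where

$$b_u(z)=l_u'(z_u)\big(m_u(z)-s(l_u(z_u))\big)=B_u(z_u,\theta_u(z)),$$

and $B_u(y,\theta)=l'_u(y)\big(s(l_u(y)+\theta)-s(l_u(y))\big)$. The derivatives of $l_u$ grow at most linearly in $|l_u|$, while $s'$, $s''$ and $\phi'$ decay exponentially. So for $|\theta|\le2$,

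$$|B_u|\le CM|\theta|,\qquad|\partial_yB_u|\le CM^2|\theta|,\qquad|\partial_\theta B_u|\le CM,\qquad\Big|\frac{d\phi(h'_u)}{dz_u}\Big|\le CM.\tag{8}$$

By (7) and (8), the absolute row sums of $\nabla b$ are at most $CM^2\zeta\le1/2$. This matrix is symmetric, so its operator norm is also at most $1/2$. By Lemma 4.2 and (8), $m_v$ is $CM$-Lipschitz in the maximum norm.

For a noise vector $\omega=(\omega^0,\dots,\omega^T)$, define

$$z^0=\omega^0,\qquad z^{t+1}=(1-\tau)z^t+\tau b(z^t)+\sqrt{2\tau}\,\omega^{t+1}.\tag{9}$$

Integration by parts gives $\mathbb E_\pi z_u^2=1+\mathbb E_\pi z_ub_u$, so $\mathbb E_\pi z_u^2\le C$. For standard Gaussian $\omega$, Theorem 2.5 therefore gives

$$|\mathbb E\,m_v(z^T)-\mathbb E_\pi m_v|\le CM\sqrt n\,e^{-Q/2}.\tag{10}$$

**Lemma 5.1** *Each map $\omega\mapsto z^t$ is $\operatorname{poly}(Q)$-tame, uniformly in $t$.*

*Proof.* By Lemma 4.3 and Section 2.4, $b$ is $A$-tame for some $A=\operatorname{poly}(Q)$ with $A\ge1$. The noise $\omega^{t+1}$ enters through new coordinates, so

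$$\|\nabla z^{t+1}\|^2\le(1-\tau/2)^2\|\nabla z^t\|^2+2\tau.$$

Hence $\|\nabla z^t\|\le2$. Put $y=1/(64A^2)$ and $J_t=\sum_{k\ge2}\|\nabla^kz^t\|y^k/k!$, so that $J_0=0$. If $J_t\le y$, then Faà di Bruno's formula gives

$$J_{t+1}\le(1-\tau/2)J_t+\tau\sum_{k\ge2}(3Ay)^k\le(1-\tau/2)y+18\tau A^2y^2\le y.$$

Thus $z^t$ is $(1/y)$-tame for all $t$. ∎

### 5.2 Limited independence suffices

Tameness gives good polynomial approximations under Gaussian noise. These need not remain good under other noise. The next lemma, proved in Appendix C, shows that the approximations do continue to satisfy *local equations*. Lemma 4.2 will then force them to be close to the true values.

**Lemma 5.2** *Let $A,p\ge1$ and $\delta\le c_1/(Apr^2)$, for a small absolute constant $c_1$. Let $\xi$ be a standard Gaussian vector, and let $\tilde\xi$ have $2r^2$-wise independent standard Gaussian coordinates. To each real $\delta$-tame function $X$ we can assign a function $\hat X$, with $|\hat X-\mathbb EX(\xi)|\le1$ everywhere, so that the following hold. Norms are taken under $\tilde\xi$.*

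1. *$|\mathbb E\hat X(\tilde\xi)-\mathbb EX(\xi)|\le2^{-r}$.*
2. *If $X$ is affine, then $\|\hat X-X\|_2\le2^{-r}$.*
3. *If $Y=F(X_1,\dots,X_p)$, where $F$ is $A$-tame and $Y,X_1,\dots,X_p$ are $\delta$-tame, then $\|\hat Y-F(\hat X_1,\dots,\hat X_p)\|_2\le2^{-r}$.*

Following Kane [12], let $\tilde\omega=\Lambda^{-1/2}\sum_{i=1}^\Lambda\tilde\xi^{(i)}$, where the $\tilde\xi^{(i)}$ are independent copies of $\tilde\xi$.

**Lemma 5.3** *For a suitable $\Lambda=\operatorname{poly}(Q)$ the following hold.*

(a) *Replacing Gaussian noise by $\tilde\omega$ in (9) changes $\mathbb E\,m_v(z^T)$ by at most $2^{-r/2}$.*

(b) *Suppose $|W|>4Q$. Under $\tilde\omega$, with probability at least $1-e^{-Q}$, at each time $t\le T$ at most half of the vertices $u\in W$ satisfy $|Mz_u^t+c_u|\le2\log Q$.*

*Proof.* (a) Replace the summands of $\tilde\omega$ by Gaussians one at a time, conditioning on the other summands. It suffices to compare $\omega=\omega_*+\xi/\sqrt\Lambda$ with $\omega=\omega_*+\tilde\xi/\sqrt\Lambda$, for an arbitrary fixed $\omega_*$.

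Consider the following as functions of $\xi$:

- the coordinates $\omega_u^t$ and $z_u^t$;
- the quantities $\theta_u(z^t)$ and $m_v(z^T)$;
- the values $x_a(h'(z^t))$ at all inner nodes of the trees rooted at $v$ and at the vertices of $W$.

By Lemmas 4.3 and 5.1, each is $\operatorname{poly}(Q)/\sqrt\Lambda$-tame. They are linked by (2), by (9) with $b_u=B_u(z_u,\theta_u)$, by the definition of $\theta_u$, and by $m_v=s(x_{\rm root})$. Each of these equations expresses one quantity as a $\operatorname{poly}(Q)$-tame function of at most $d+3$ others. For large enough $\Lambda=\operatorname{poly}(Q)$, Lemma 5.2 shows that under $\tilde\xi$ the hatted quantities satisfy every equation up to an $L^2$ error $\rho=2^{-r}$. Moreover $\hat x_a\le X_0+1$ at regular nodes, and $|\hat\theta_u|\le2$.

Let $D_t=\max_u\|z_u^t-\hat z_u^t\|_2$, so that $D_0\le\rho$. Apply Lemma 4.2 with $h=h'(z^t)$ and $\tilde h=h'(\hat z^t)$. By (8) we may take $\kappa=CMD_t$, and so

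$$\|\theta_u-\hat\theta_u\|_2\le C(\zeta MD_t+n\rho).$$

Now change the first argument of $B_u$ and then the second. By (8),

$$D_{t+1}\le(1-\tau+C\tau M^2\zeta)D_t+CMn\rho\le D_t+CMn\rho.$$

Applying Lemma 4.2 at time $T$ gives $\|m_v-\hat m_v\|_2\le CM^2Tn\rho$. By part 1 of Lemma 5.2, one replacement changes the expectation by at most $CM^2Tn\rho$. The total over the $\Lambda$ replacements is at most $2^{-r/2}$.

(b) Let $g^t$ solve (9) with $b=0$. By (8), $|z_u^t-g_u^t|\le CM\zeta$. So the condition in (b) implies $|g_u^t+c_u/M|\le w$, where $w=10^{-3}$. For $S\subseteq W$ of size $Q$, put

$$Y=\exp\Big(-w^{-2}\sum_{u\in S}(g_u^t+c_u/M)^2\Big).$$

Under Gaussian noise the $g_u^t$ are independent Gaussians with variances in $[1,4]$, so $\mathbb EY\le w^Q$. Also $Y$ is a $\operatorname{poly}(Q)$-tame function of $Q$ linear forms in $\omega$. The same replacement argument, using parts 1–3 of Lemma 5.2, gives $\mathbb EY\le w^Q+2^{-r/2}$ under $\tilde\omega$.

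If all of $S$ satisfies the condition, then $Y\ge e^{-Q}$. So this event has probability at most $2(ew)^Q$. If more than half of $W$ satisfies the condition, then so does at least a $4^{-Q}$ fraction of the sets $S$. By Markov's inequality and a union bound over $t$, the failure probability is at most $2(T+1)(4ew)^Q\le e^{-Q}$. ∎

We realize $\tilde\xi$ with a short seed as follows. Each coordinate is the Gaussian quantile of a uniform variable in $[0,1]$. The first $r$ binary digits of these variables are the values of a random polynomial of degree less than $2r^2$ over $\mathbb F_{2^r}$. The remaining digits are fully independent.

The algorithm sees only the first $r$ digits and uses the midpoint of the resulting interval. Except with probability $2^{-r/3}$, all the uniform variables are at distance at least $2^{-r/2}$ from 0 and 1. In that case the rounding changes each coordinate of $\tilde\omega$ by at most $2^{-r/3}$. The seed has $2r^3\Lambda=\operatorname{poly}(Q)$ bits.

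### 5.3 The algorithm

*Proof of Theorem 1.2.* We describe a recursive procedure. It takes a level-$j$ instance with $|h_u|\le Q/4$ on $W$ and estimates the marginal of a free vertex $v$. A query about a vertex that has just been pinned is answered by its spin. Real arithmetic is done to $r$ binary places, and outputs are clipped to $[0,1]$.

We need one subroutine. If all of $W\setminus\{u\}$ is pinned, then by (1) we can compute $\Theta_u$ from at most $d+1$ calls on instances with no soft vertices. The marginals involved are at most $s(X_0)<1$, so their errors are multiplied by at most $C$.

1. *If $W=\emptyset$,* regard the instance as having level $j+1$, with soft set $U\cap\Pi_{j+1}$ and fields $\log\lambda$.

2. *If $0<|W|\le4Q$,* enumerate the pinnings of $W$. Changing $\sigma_u$ from 0 to 1 multiplies the probability of a pinning by $e^{h_u+\Theta_u}$, so the subroutine gives all these probabilities. Use them to average the recursive estimates of the marginal of $v$.

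3. *If $|W|>4Q$,* compute the $\bar\Theta_u$ by the subroutine, and then the $c_u$. For each seed, run (9) and estimate $m_v(z^T)$. Return the average over the seeds. To estimate any $m_w(z)$, pin each $u\in W$ with $h'_u(z)>Q/4$ to 1 and each with $h'_u(z)<-Q/4$ to 0, and make a recursive call. If more than half of $W$ would remain soft, abandon the seed and give it the value 0.

*Running time.* Each call either increases the level or at least halves $|W|$. The recursion therefore has depth $O(L\ell)=O(\ell^5)$. Each invocation makes $\exp(\operatorname{poly}(Q))$ calls and does that much additional work. The total time is $\exp(\operatorname{poly}(\ell))$.

*Error.* Suppose all calls made by an invocation have error at most $\varepsilon'\le e^{-\ell^2}$. In case 2 the output has error at most $CQ\varepsilon'$.

In case 3 the $\bar\Theta_u$ have the required accuracy $\zeta$. Since $|\Theta_u|\le C$, the pinning conditions on an event of probability at least $1-Cne^{-Q/4}$. So each $m_w$ is estimated to within $\varepsilon''=\varepsilon'+Cne^{-Q/4}$, and each $b_u$ to within $MQ\varepsilon''$.

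A step of (9) contracts the maximum norm by the factor $1-\tau/2$. Outside the exceptional event for rounding, and until the seed is abandoned, the computed trajectory therefore stays within $3MQ\varepsilon''$ of the exact trajectory driven by $\tilde\omega$.

A vertex that remains soft has $|l_u|\le Q/4+C$. Hence it has $|Mz_u+c_u|\le\log Q$ on the computed trajectory, and at most $2\log Q$ on the exact one. By Lemma 5.3(b), a seed is abandoned with probability at most $e^{-Q}+2^{-r/3}$.

Combining these bounds with (10), Lemma 5.3(a) and the Lipschitz bound on $m_v$, the output has error at most $e^\ell\varepsilon'+e^{-Q/5}$. By induction over the depth, every call has error at most $\exp(O(\ell^6)-\ell^7/5)\le e^{-\ell^2}$.

Finally, order the vertices as $v_1,\dots,v_n$. Then

$$Z=\gamma^{|E|}\prod_{i=1}^n\Pr(\sigma_{v_i}=0\mid\sigma_{v_1}=\dots=\sigma_{v_{i-1}}=0)^{-1}.$$

Each probability is at least $1-s(X_0)$, and is given by a marginal in a level-0 instance with $W=\emptyset$. The resulting relative error is at most $Cne^{-\ell^2}\le\varepsilon$. ∎

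*Proof of Corollary 1.3.* The claim for regular graphs is immediate. For the other two claims we need $k$-uniqueness for all $k\le d$. It holds for $k\le1$ because $|f'|<1$. For the hard-core model, the threshold $k^k/(k-1)^{k+1}$ is decreasing in $k$.

For the Ising model we have $f(0)=0$. Let $x^\star$ be the fixed point on the $k$-ary tree. Apply (11) below to $d$ children, of which $k$ have value $x^\star$ and the rest have value 0. This gives $kf'(x^\star)^2\le1/d\le1/k$. ∎

## References

[1] R. Adamczak and P. Wolff. Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. *Probab. Theory Related Fields*, 2015.

[2] N. Anari, K. Liu and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. FOCS 2020.

[3] X. Chen, Z. Chen, Y. Yin and X. Zhang. Rapid mixing at the uniqueness threshold. arXiv:2411.03413.

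[4] X. Chen, Z. Ju, T. Miao, Y. Yin and X. Zhang. Edge-tilting field dynamics: rapid mixing at the uniqueness threshold and optimal mixing for Swendsen–Wang dynamics. arXiv:2604.10525.

[5] Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.

[6] Y. Chen, M. Welling and A. Smola. Super-samples from kernel herding. UAI 2010.

[7] A. Dalalyan and A. Karagulyan. User-friendly guarantees for the Langevin Monte Carlo with inaccurate gradient. *Stochastic Process. Appl.*, 2019.

[8] W. Feng, H. Guo, C. Wang, J. Wang and Y. Yin. Towards derandomising Markov chain Monte Carlo. FOCS 2023.

[9] A. Galanis, D. Štefankovič and E. Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. *Combin. Probab. Comput.*, 2016.

[10] T. Helmuth. Ising model observables and non-backtracking walks. arXiv:1209.3996.

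[11] Z. Ju, J. Liu and Y. Yin. Fine-grained complexity across the computational phase transition. arXiv:2611.02702.

[12] D. Kane. A small PRG for polynomial threshold functions of Gaussians. FOCS 2011.

[13] Y. T. Lee, R. Peng and D. Spielman. Sparsified Cholesky solvers for SDD linear systems. Preprint, 2015.

[14] L. Li, P. Lu and Y. Yin. Correlation decay up to uniqueness in spin systems. SODA 2013.

[15] T. Miao. Near-linear-time sampling of the ferromagnetic Ising model at the tree uniqueness threshold. arXiv:2611.04786.

[16] V. Patel, G. Regts and A. Stam. A near-optimal zero-free disk for the Ising model. arXiv:2311.05574.

[17] G. Pisier. Probabilistic methods in the geometry of Banach spaces. *Lecture Notes in Math.* 1206, 1986.

[18] A. Sinclair, P. Srivastava, D. Štefankovič and Y. Yin. Spatial mixing and the connective constant: optimal bounds. *Probab. Theory Related Fields*, 2017.

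[19] A. Sinclair, P. Srivastava and M. Thurley. Approximation algorithms for two-state anti-ferromagnetic spin systems on bounded degree graphs. arXiv:1107.2368.

[20] A. Sly and N. Sun. Counting in two-spin models on $d$-regular graphs. *Ann. Probab.*, 2014.

[21] D. Weitz. Counting independent sets up to the tree threshold. STOC 2006.

[22] Y. Yin and X. Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741.

# Appendix

## A Proof of Lemma 2.2

Let $g=-f'\in(0,1)$, $\nu=(\log g)'$ and $\kappa=(1+\beta\gamma)/(1-\beta\gamma)$. In terms of $t=f(x)$, direct computation gives

$$g=\kappa-\frac{\gamma e^t+\beta e^{-t}}{1-\beta\gamma},\qquad\nu=\frac{\gamma e^t-\beta e^{-t}}{1-\beta\gamma},\qquad\nu^2=(\kappa-g)^2-(\kappa^2-1).$$

So $g$ is concave in $t$, $\nu$ is strictly decreasing in $x$, and $|\nu|$ is a strictly decreasing function of $g$. We claim that $k$-uniqueness implies

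$$\sum_{i\le k}g(x)g(x_i)\le\frac1k\qquad\text{whenever }x=\log\lambda+\sum_{i\le k}f(x_i).\tag{11}$$

By concavity we may assume that all the $x_i$ have a common value $y$. The product $g(x)g(y)$ tends to 0 as $y\to\pm\infty$, so it has a maximum. At the maximum, $\nu(y)=kg(y)\nu(x)$.

If $\nu(x)=0$, then $\nu(y)=0$, so $x=y=x^\star$ and (11) holds. Otherwise $\nu(x)$ and $\nu(y)$ have the same sign. Then $g$ is monotone between $x$ and $y$, and $x^\star$ lies in this interval.

Suppose $g(y)<g(x)$. Then $|\nu(y)|>|\nu(x)|$, so $kg(x^\star)\ge kg(y)>1$, contradicting $k$-uniqueness. Hence $g(y)\ge g(x)$. This gives $|\nu(y)|\le|\nu(x)|$, and so $kg(x)\le kg(y)\le1$. This proves (11).

If $\beta>0$, put $\phi'=\sqrt g$. If $\beta=0$, put $\phi'(x)=\sqrt{g(x)}\min(1,e^{(X-x)/2})$ for a large constant $X$. In both cases $\phi'$ is of order $e^{-|x|/2}$. The partial derivative of $\phi(x)$ with respect to $\phi(x_i)$ has absolute value

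$$a_i=\phi'(x)g(x_i)/\phi'(x_i).$$

If $\beta>0$, or if all $x_i\le X$, then $a_i^2\le g(x)g(x_i)$. Otherwise $\beta=0$ and $x_{\max}=\max_ix_i>X$. In this case $x\le C-x_{\max}$, so

$$a_i^2\le Ce^{-x_{\max}}e^{x_{\max}-X}\le(d+1)^{-2}$$

once $X$ is large enough. Thus $a_i\le1$ always, and $\sum_ia_i^2\le1/k$ under $k$-uniqueness. The lemma follows from the mean value theorem and the Cauchy–Schwarz inequality. ∎

## B Proof of Lemma 4.3

Fix $h$. The law of $\sigma_W$ has full support, because no two soft vertices are adjacent. The off-diagonal entries of the matrix in Theorem 2.4 are

$$\frac{\operatorname{Cov}(\sigma_u,\sigma_w)}{\operatorname{Var}(\sigma_u)}=\frac{\partial\Theta_u}{\partial h_w}.$$

By (7), its absolute row sums are at most $C\zeta=O(\ell^{-3/2})$ under every pinning. So the spectral gap is at least $1/(2|W|)$. In particular, every function $A$ of $\sigma_W$ satisfies

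$$\operatorname{Var}A\le\sum_{u\in W}\mathbb E(\partial_uA)^2,\tag{12}$$

where $\partial_uA$ is the difference between the values of $A$ at $\sigma_u=1$ and at $\sigma_u=0$.

For a symmetric $k$-tensor $B$, define the Appell polynomial

$$A_B(\sigma)=\Big\langle B,\ \nabla_y^k\,\frac{e^{y\cdot\sigma_W}}{\mathbb E\,e^{y\cdot\sigma_W}}\Big|_{y=0}\Big\rangle.$$

For $k\ge1$ it has mean zero, and every function $Y$ of the spins satisfies

$$\langle B,\nabla_h^k\,\mathbb E_hY\rangle=\operatorname{Cov}(Y,A_B).\tag{13}$$

Let $c_k$ be the supremum of $\|A_B\|_2/|B|_{\rm HS}$, so that $c_0=1$. Applying $\partial_u$ multiplies $e^{y\cdot\sigma_W}$ by $e^{y_u}-1$ or by $1-e^{-y_u}$, according to the value of $\sigma_u$. By Leibniz's rule,

$$|\partial_uA_B|\le\sum_{i=1}^k\binom ki|A_{B_{u,i}}|,$$

where $B_{u,i}$ is $B$ with its first $i$ indices set to $u$. Since $\sum_u|B_{u,i}|_{\rm HS}^2\le|B|_{\rm HS}^2$, inequality (12) and Minkowski's inequality give $c_k\le\sum_{i\ge1}\binom kic_{k-i}$. As $e^{1/2}-1<1$, induction yields $c_k\le2^kk!$. By (13),

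$$\|\nabla^k_h\,\mathbb E_hY\|\le2^kk!\sqrt{\operatorname{Var}Y}.$$

Take $Y=\sum_ua_u\sigma_u$ with $|a|=1$. Then $\operatorname{Var}Y\le1$ by (12), which proves the first claim. Taking $Y=\sigma_w$ shows that every marginal of every level-$j$ instance is $2$-tame.

Now let $a$ be a regular non-root node. By (1), $f(x_a)=\log((1-(1-\beta\gamma)p)/\gamma)$, where $p\le s(X_0)<1$ is such a marginal. So $f(x_a)$ is $C$-tame. If $a$ is soft, its children are regular nodes or leaves, so $x_a$ is $C$-tame by (2), and hence so is $f(x_a)$. Thus every term $f(x_i)$ in (2) is $C$-tame, and the second claim follows. ∎

## C Proof of Lemma 5.2

Let $P_X$ be the orthogonal projection of $X$, in Gaussian $L^2$, onto the polynomials of degree less than $r$. Write $\bar X=\mathbb EX(\xi)$, and let $\hat X$ be $P_X$ clipped to $[\bar X-1,\bar X+1]$. Put $\alpha=1/(16A\sqrt p)$.

Gaussian integration by parts gives $\mathbb E\nabla^i(X-P_X)=0$ for $i<r$. Also $\nabla^rP_X=0$. Apply Theorem 2.6 once to $X$ and $r$ times to $X-P_X$. Under $\xi$ we obtain

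$$\|X-\bar X\|_{2r}\le c_0\sqrt{2r}\,\delta\le\alpha/2,\qquad\|X-P_X\|_{2r}\le(c_0\sqrt{2r}\,\delta)^rr!\le(\alpha/2)^r.$$

Hence $\|P_X-\bar X\|_{2r}\le\alpha$. Polynomials of degree at most $2r^2$ have the same expectation under $\xi$ and $\tilde\xi$, so this last bound also holds under $\tilde\xi$. Since $|P_X-\hat X|\le|P_X-\bar X|^r$, we get

$$\|P_X-\hat X\|_2\le\alpha^r\tag{14}$$

under $\tilde\xi$. Parts 1 and 2 follow, because $\mathbb EP_X(\tilde\xi)=\bar X$, and $P_X=X$ when $X$ is affine.

For part 3, write $\mathbf P=(P_{X_1},\dots,P_{X_p})$ and $\bar{\mathbf X}=(\bar X_1,\dots,\bar X_p)$. Let $F_r$ be the Taylor polynomial of $F$ at $\bar{\mathbf X}$ of degree less than $r$. Tameness gives $|F(y)-F_r(y)|\le(A|y-\bar{\mathbf X}|)^r$ for all $y$. So under both laws

$$\|F(\mathbf P)-F_r(\mathbf P)\|_2\le(A\sqrt p\,\alpha)^r=16^{-r}.\tag{15}$$

Since $F$ is $A$-Lipschitz, under $\xi$ we have

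$$\|P_Y-F_r(\mathbf P)\|_2\le\alpha^r+A\sqrt p\,\alpha^r+16^{-r}\le3\cdot16^{-r}.$$

The square of $P_Y-F_r(\mathbf P)$ is a polynomial of degree at most $2r^2$, so the same bound holds under $\tilde\xi$. Combining it with (14), (15) and the Lipschitz bound gives

$$\|\hat Y-F(\hat X_1,\dots,\hat X_p)\|_2\le6\cdot16^{-r}\le2^{-r}.\qquad∎$$
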